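\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dod}{\omega_{dod}}

\begin{document}
\title{The Dodecahedral Theorem without a Computer}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a packing of unit balls in three-space, no Voronoi cell is smaller in volume
than the regular dodecahedron circumscribed about a unit ball. This article proves
this theorem of Hales and McLaughlin, in its truncated form and with the case of
equality, by calculus and Euler's formula. It uses no graph generation, linear
programming, or interval arithmetic.
\end{abstract}

\section{Introduction}

A \emph{packing} is a set $\Lambda\subset\mathbb R^3$ with mutual distances at
least $2$. The Voronoi cell $\Omega(\Lambda,v)$ is the set of points to which $v$
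is a nearest element of $\Lambda$. The regular dodecahedron of inradius $1$ occurs
as such a cell. Its volume and circumradius are
\[
\dod=10\sqrt{130-58\sqrt5}=5.550291\ldots,\qquad
t=\sqrt{15-6\sqrt5}=1.258408\ldots .
\]
The dodecahedral theorem says that every cell has volume at least $\dod$.

\subsection{History}

L.~Fejes T\'oth posed the problem \cite{FT43} and solved it for cells with at most
twelve neighbors within distance $2t$ \cite{FT64}. Weaker bounds for all cells are
due to Rogers \cite{Ro} and Muder \cite{Mu}. The first full proof, by Hales and
McLaughlin \cite{HM}, reduces the problem to $206$ machine-generated graphs. These
are eliminated by linear programs whose constraints come from interval arithmetic
in up to seven variables.

Hales later gave a second proof, which also bounds the surface area
\cite{DSP,Ha}. It compares the cell with a sum of linear weights of the neighbors
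and then invokes the inequality $L_{12}$ from his proof of the Kepler conjecture.
That inequality requires about $25{,}000$ graphs. Anstreicher \cite{An13} proposed
an approach through spherical codes.

\subsection{The thirteen spheres problem}

The difficulty lies in cells with thirteen or more neighbors, and the method used
here descends from solutions of the thirteen spheres problem. Area estimates
combined with the nonexistence of a particular planar map go back to Sch\"utte and
van der Waerden \cite{SW} and Leech \cite{Le}. Spherical Delaunay triangulations
are used in \cite{An04,Ma}. Hsiang \cite{Hs} exploits the area wasted around a
vertex of degree six. Quantitative versions appear in \cite{BS,MT}.

Other borrowed ideas are the linear weight (Hales), the estimate of one face at a
time (Fejes T\'oth, Muder), the pairing of an obtuse triangle with its neighbor
(Moln\'ar \cite{Mo}), and signed angles as coordinates for Delaunay triangulations
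(Rivin \cite{Ri}). No theorem from these sources is assumed.

\subsection{Differences}

The enumeration of graphs is replaced by one observation. A triangulation of the
sphere with at least thirteen vertices has a vertex of degree three, a vertex of
degree at least seven, or two nonadjacent vertices of degree six. The inequalities
in many variables are replaced by four comparisons of convex functions of one
variable. The argument does not yield the surface area theorem or $L_{12}$.

\section{Outline}

\subsection{Formulation}

Let $B$ be the closed ball of radius $t$ about the origin, and let
$y_+=\max(y,0)$.

\begin{theorem}\label{thm:dodec}
If $\Lambda$ is a packing containing $0$, then
\[
V:=\vol(\Omega(\Lambda,0)\cap B)\ge\dod ,
\]
with equality if and only if $\Omega(\Lambda,0)$ is a regular dodecahedron of
inradius $1$.
\end{theorem}

The truncated cell of \cite{HM} lies between $\Omega\cap B$ and $\Omega$, so this
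contains the main theorem of that article. The ``if'' part is clear, since such a
dodecahedron is centered at $0$ and lies in $B$.

\subsection{Standing assumptions}

Delete the points of $\Lambda$ of norm greater than $2t$. Then add points of norm
exactly $2t$ for as long as the set remains a packing. Neither step changes
$\Omega\cap B$. Write the nonzero points as
\[
v_i=2h_ix_i,\qquad |x_i|=1,\qquad h_i=1+\delta_i\in[1,t],\qquad 1\le i\le N,
\]
and let $P$ be the new cell of $0$. Let $\eta_{ij}\le\infty$ be the circumradius
of $\{0,v_i,v_j\}$. Set
\[
\eta(h)=2/\sqrt{4-h^2},\qquad \varrho(h)^2=\eta(h)^2-h^2 .
\]

\begin{lemma}\label{lem:basic}\mbox{}
\begin{enumerate}
\item Every unit vector makes an angle less than $\arccos(t/2)$ with some $x_i$.
In particular, $P$ is bounded.
\item $|x_i-x_j|^2\ge\max(t^{-2},\,1-\delta_i-\delta_j)$ for $i\ne j$.
\item $\eta_{ij}\ge\eta(h_i)\ge2/\sqrt3$. The cell $P$ has $N$ faces, and the
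$i$th face $F_i$ contains the disk of radius $\varrho(h_i)$ about $v_i/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $x\cdot x_i\le t/2$ for all $i$, then
$|tx-h_ix_i|^2\ge1+\delta_i(h_i+1-t^2)\ge1$, and $2tx$ could be added.

(2) The packing condition reads $h_ih_j|x_i-x_j|^2\ge1-y^2$, where $y=|h_i-h_j|$.
Now use $h_ih_j\le t(t-y)\le t^2(1-y^2)$ and
$h_ih_j(1-\delta_i-\delta_j)\le1-y^2$.

(3) The minor arcs cut from the circumcircle by the three sides have total angle
at most $2\pi$. Hence $\arcsin(h_i/\eta_{ij})+2\arcsin(1/\eta_{ij})\le\pi$. The
left side decreases with $\eta_{ij}$ and equals $\pi$ at $\eta(h_i)$. By (2),
$v_i/2\in P$. The line where the $i$th and $j$th bisectors meet has distance
$\eta_{ij}$ from $0$, and hence distance at least $\varrho(h_i)>0$ from $v_i/2$.
\end{proof}

\subsection{Proof outline}

Put $L(\delta)=(1-\delta/0.175)_+$. Section~\ref{sec:ft} proves the theorem when
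$\sum L(\delta_i)\le12$. In the remaining case $N\ge13$.

The truncated cell is $B$ with $N$ caps removed, so we need the caps to overlap
substantially. Section~\ref{sec:geo} bounds the overlap below by a sum of scores
over the Delaunay triangulation of the $x_i$. Section~\ref{sec:main} estimates the
score of one triangle. Section~\ref{sec:class} shows that one of the three
exceptional patterns of degrees occurs and forces a surplus.
Section~\ref{sec:end} checks that the surplus is enough.

\section{Computation}

Each numerical assertion below comes from evaluating explicit elementary functions
at stated points, and can be checked on a pocket calculator. The passage from
points to intervals is by monotonicity or convexity. The longest calculation is
Table~\ref{tab}. Decimals in definitions are exact.

\section{Fejes T\'oth's Reduction}\label{sec:ft}

This section proves a weighted form of Fejes T\'oth's theorem on twelve faces.

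\begin{theorem}\label{thm:ft}
Theorem~\ref{thm:dodec} holds if $\sum_iL(\delta_i)\le12$.
\end{theorem}

\subsection{An integral over edges}

The edges of the dodecahedron have distance $\eta_0$ from its center, where
$\eta_0^2=(5-\sqrt5)/2$. Set $a=\eta_0^2t/3=0.5796926\ldots$, and define $Q$ by
\[
Q(t)=0,\qquad Q'(r)=\bigl(\tfrac13\min(r,t)^3-a\bigr)/r^2 .
\]
For $r\le t$ this is the convex function $r^2/6+a/r-0.7245873\ldots$. It is
nonpositive on $[2/\sqrt3,t]$ and positive beyond $t$. Its minimum, at
$r=1.2025\ldots$, exceeds $-0.00152$.

On a face at height $h$, let $\vartheta$ be the polar angle about the foot of the
perpendicular from $0$, and let $r$ be the distance from $0$. The element of solid
angle is $hr^{-2}\,dr\,d\vartheta$. Therefore
\begin{equation}\label{eq:J}
V=4\pi a+\sum_iJ_i,\qquad
J_i=h_i\oint_{\partial F_i}\bigl(Q(r)-Q(h_i)\bigr)\,d\vartheta .
\end{equation}

Suppose $h=1$. Take a line in the plane of the face at distance
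$\eta\in[2/\sqrt3,t]$ from $0$, and let $I=-\int Q\,d\vartheta$ over its chord in
$B$. With $X^2=\eta^2-1$ and $Y^2=t^2-\eta^2$, we have
$r^2=1+X^2\sec^2\vartheta=\eta^2+y^2$ on the chord, and
\[
\frac{dI}{dX}=-\int_{-Y}^{Y}\Bigl(\frac13-\frac a{r^3}\Bigr)dy
=\frac{2Y}3\Bigl(\frac{\eta_0^2}{\eta^2}-1\Bigr).
\]
So $I$ attains its maximum $b$ only at $\eta=\eta_0$. Applied to the
dodecahedron, (\ref{eq:J}) gives $\dod=4\pi a-24\pi Q(1)-60b$. Hence
$b=0.001546\ldots$, and
\begin{equation}\label{eq:dod}
\dod=4\pi a+12b-12\mu,\qquad \mu:=2\pi Q(1)+6b=0.146074\ldots .
\end{equation}

\subsection{One face}

\begin{lemma}\label{lem:face}
A face with $k$ edges at height $h=1+\delta$ has $J\ge(6-k)b-\mu L(\delta)$. The
inequality is strict if $\delta>0$.
\end{lemma}

\begin{proof}
Note that $0.83<\mu/0.175<0.84$.

\emph{Case $\delta\le0.02$.} Let $E=-h\int Q\,d\vartheta$ over
$\partial F\cap B$. Then $E\le2\pi h(0.00152)<0.0098$. On an edge,
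$d\vartheta=\sqrt{\eta^2-h^2}\,dy/(r^2-h^2)$. Since $\eta^2\ge4/3$, this is at
most $(4-3h^2)^{-1/2}$ times the same expression with $h=1$. Thus
$kb\ge E\sqrt{4-3h^2}/h\ge(1-7.1\delta)E$, and $E\le kb+0.07\delta$.
Differentiation gives $2\pi hQ(h)\le2\pi Q(1)-1.28\delta$. Together these give
$J\ge(6-k)b-\mu+1.2\delta$.

\emph{Case $0.02\le\delta\le0.16$.} Since $k\ge3$, it is enough that
\[
2\pi h\bigl(Q(h)+0.00152\bigr)+3b<\mu L(\delta).
\]
The left side is convex. At the endpoints the inequality reads $0.1242<0.1294$
and $0.0115<0.0125$.

In the other cases put $D(h)=Q(\eta(h))-Q(h)$, and note that $Q$ increases
beyond $\eta(h)$.

\emph{Case $0.16\le\delta\le0.19$.} Here $\varrho^2\ge0.1319$, and
$dQ/d(r^2)\ge0.0099$ for $\eta(h)^2\le r^2\le\eta(h)^2+3\varrho^2$. The directions
in which $\partial F$ is within $\varrho\sec\psi$ of the foot have measure at most
$2k\psi$. Averaging $\tan^2\psi$ over $[0,\pi/k]$ gives
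\[
J\ge2\pi hD(h)+0.0095\Bigl(\frac k\pi\tan\frac\pi k-1\Bigr)
\ge2\pi hD(h)+(6-k)b-0.0005 .
\]
The last step needs checking only for $k=3,4,5$. Now $D$ is increasing,
$D(1.175)>0.00015$, and $D'<0.063$ on $[1.16,1.175]$. So
$2\pi hD(h)>0.001-0.47(0.175-\delta)_+$, which suffices.

\emph{Case $\delta\ge0.19$.} If $h\le1.215$, then $Q(h)\le Q(1.19)$, so
$D(h)\ge D(1.19)>0.00076$. If $h\ge1.215$, use $\eta(h)\ge h+0.028$ and
\[
Q'(r)\ge\min\bigl(0.05,\ 0.012+0.9(r-1.215)\bigr)\quad\text{on }[1.215,1.287]
\]
to get $D(h)>0.00068$. Either way $J\ge2\pi hD(h)>3b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ft}]
Euler's formula gives $\sum(6-k_i)\ge12$. By (\ref{eq:J}), (\ref{eq:dod}), and
the lemma,
\[
V\ge\dod+\mu\Bigl(12-\sum L(\delta_i)\Bigr)\ge\dod .
\]
If $V=\dod$, then every $h_i=1$, $N=12$, and every edge is a chord of $B$ at
distance $\eta_0$ from $0$. The faces are then regular pentagons, and $P$ is the
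regular dodecahedron. No points were added to the packing, and the deleted points
do not cut $P\subset B$. So $P$ is the original cell.
\end{proof}

\section{Geometry of Voronoi Cells}\label{sec:geo}

\subsection{Overlapping caps}

A plane at height $h$ cuts from $B$ a cap of volume $c(h)=\pi(t-h)^2(2t+h)/3$. Put
\[
\kappa_{ij}=(9-6\eta_{ij}^2)_+^2 .
\]
This equals $1$ when the balls at $0,v_i,v_j$ touch one another.

\begin{lemma}\label{lem:caps}
$196\,V\ge196\bigl(\vol B-\sum_ic(h_i)\bigr)+1.8\sum_{i<j}\kappa_{ij}$.
\end{lemma}

\begin{proof}
Radial projection shows that $\vol B-V$ is the sum of the integrals of
$(h_i/3)(t^3/r^3-1)$ over $F_i\cap B$. The integral over the whole disk in which
the plane of $F_i$ meets $B$ is $c(h_i)$.

Suppose $p=3/2-\eta_{ij}^2>0$, and note that $p\le1/6$. Four points of a packing
cannot all lie within a distance $r<\sqrt{3/2}$ of one point, because their six
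squared distances would sum to at most $16r^2<24$. So $F_i$ and $F_j$ share an
edge containing the segment $r^2\le3/2$ of their common line. In each of the two
planes, erect the outward perpendicular half-strip on this segment. By convexity,
the half-strips in one plane overlap neither the face nor each other.

Let $O$ be the integral over the parts in $B$ of the two half-strips of
$\{i,j\}$. It suffices to show $196\,O\ge64.8p^2=1.8\kappa_{ij}$. Use the
coordinate $y$ along the edge and $q=t^2-r^2$. Since $h_i,h_j\ge1$,
\[
O\ge\int_{-\sqrt p}^{\sqrt p}\int_0^{t^2-3/2+p-y^2}qf\,dq\,dy,\qquad
f=\frac{(1-q/t^2)^{-3/2}-1}{3q\sqrt{t^2-1-q-y^2}} .
\]
The function $f$ is a product of log-convex functions of $(q,y^2)$. Its tangent
plane at $(0.144,0.034)$ gives $f\ge0.365+1.177q+0.688y^2$. Integration yields
\[
O/p^2\ge0.003p^{-3/2}+0.0532p^{-1/2}+0.3149p^{1/2}+0.4111p^{3/2}.
\]
The right side is convex in $\log p$. At $p=1/6$ it has negative derivative and
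exceeds $0.3309>64.8/196$.
\end{proof}

\subsection{Triangles and darts}

\emph{From here on, angles are measured in degrees.}

Triangulate the faces of the convex hull of the $x_i$ and project to the unit
sphere. This is a Delaunay triangulation with $N$ vertices and $2N-4$ triangles.
Let $\rho$ be the angular circumradius of a triangle, and put $R=2\sin\rho$ and
$g=\sec\rho$. By Lemma~\ref{lem:basic}, $R^2<4-t^2<\sec^250$.

A \emph{dart} is a triangle together with one of its sides $\{x_i,x_j\}$. Put
\[
\lambda=|x_i-x_j|,\quad \xi=\lambda^2-1,\quad d=(-\xi)_+,\quad
\chi=\min(\xi_+,1).
\]
The dart is \emph{long} if $\xi\ge0$ and \emph{short} otherwise. By
Lemma~\ref{lem:basic},
\begin{equation}\label{eq:d}
d\le\delta_i+\delta_j,\qquad d\le d_{\max}:=1-t^{-2}=0.36852\ldots .
\end{equation}
Let $90-\phi$ be the angle opposite this side in the flat triangle with the same
vertices. The three values of $\phi$ in a triangle sum to $90$. If $\xi<1/4$, then
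$\phi>0$, because $\lambda^2<2t^{-2}$.

Let $s$ be the spherical angle, at either end of the side, between the side and
the arc to the circumcenter. Give it the sign of $\phi$. The formulas for right
spherical triangles give
\begin{equation}\label{eq:trig}
\lambda=R\cos\phi,\quad \tan s=g\tan\phi,\quad
\sin s=\frac{2\sin\phi}{\sqrt{4-\lambda^2}},\quad
\cos s=\frac{\lambda\cot\rho}{\sqrt{4-\lambda^2}} ,
\end{equation}
and consequently
\begin{equation}\label{eq:ds}
\frac{\partial s}{\partial\phi}\Big|_{\lambda}=g,\qquad
\frac{\partial s}{\partial\phi}\Big|_{R}=\frac4{g(4-\lambda^2)},\qquad
\frac{\partial s}{\partial\lambda^2}\Big|_{\phi}
=\frac{90\tan s}{\pi(4-\lambda^2)} .
\end{equation}

Two facts link different triangles. The angle of a triangle at a vertex is the sum
of $s$ over its two darts there, so \emph{the values of $s$ at a vertex sum to
$360$}. Also, circumscribed caps have no vertex in their interiors, so \emph{the
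two darts on an edge satisfy $\phi+\phi'\ge0$}, and hence $s+s'\ge0$.

\subsection{Comparison with a side of length one}

When $R\ge1$, write $R=\sec u$ and $z=\tan^2u$, so that $u<50$ and
$g=2/\sqrt{3-z}$. A side of length one in the same circle has $\phi=u$ and
\[
s=s_0(u):=\arcsin\bigl(\tfrac2{\sqrt3}\sin u\bigr).
\]
Long darts have $|\phi|\le u$ and short darts have $\phi>u$. Define
\[
K(u)=s_0(u)/u,\qquad m(u)=4/(3g).
\]
Since $s_0'=g$, the function $K$ is the mean of $g$ on $[0,u]$, and $uK'=g-K$. The
Taylor series of $g$ and $K$ in $u$ are even with nonnegative coefficients. The
equilateral triangle of side one has $u=30$, $R^2=4/3$, and spherical angles
$\alpha=60K(30)=70.528779\ldots$.

\begin{lemma}\label{lem:K}\mbox{}
\begin{enumerate}
\item For fixed $\lambda\ge1$, the odd function $s-K\phi$ of $\phi$ has derivative
at least $0.128\,\xi$.
\item $dK/d(R^2)\le1/15$ for $u\le30$.
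\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $dg/dz=(3-z)^{-3/2}\ge3^{-3/2}$, and the mean of $\tan^2$ on $[0,u]$
is at most $z/3$. So $g-K\ge0.128z$. As $du/d\phi=\tan\phi/\tan u$, the derivative
in question is
\[
(g-K)\Bigl(1-\frac{\phi\tan\phi}{u\tan u}\Bigr)
\ge0.128\,z\Bigl(1-\frac{\sin^2\phi}{\sin^2u}\Bigr)=0.128\,\xi .
\]
(2) Use radians for this step. Convexity of $g$ in $z$ gives
$g-K\le(3-z)^{-3/2}(\sec^2u-\tan u/u)$. Hence
\[
\frac{dK}{dz}\le(3-z)^{-3/2}\,\frac{2u-\sin2u}{4u^2\tan u}
\le\tfrac13(3-z)^{-3/2}(1+z)^{-1/2},
\]
by $2u-\sin2u\le\frac43u^2\sin u$. The last bound is convex in $z$ and is less
than $1/15$ at $z=0$ and $z=1/3$.
\end{proof}

\subsection{Scores}

Call a triangle \emph{large} if $R^2\ge4/3$, and \emph{small} otherwise. Let
$\bar u=u$ for large triangles and $\bar u=30$ for small ones. Let $\beta=0.465$
if $\bar u>45$, and $\beta=0.44$ otherwise. For $w\in\{2,\,2.4\}$, the
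\emph{score} of a dart is
\[
\sigma_w=Z_w+\frac{w\chi\phi}{16}+\frac{0.9\,\phi}{\bar u},\qquad
Z_w=\begin{cases}wK(u)\phi&\text{(long dart)},\\
(w+\beta d)s&\text{(short dart)}.\end{cases}
\]
Give the vertex $x_i$ the weight
\[
W_i=0.445\,\delta_i+0.026\,\epsilon(\delta_i),\qquad
\epsilon(\delta)=1-(1-9\delta)_+^2 .
\]

\begin{lemma}\label{lem:edge}
The two darts on an edge $\{x_i,x_j\}$ satisfy
\[
\sigma_w+\sigma_w'\le(w+W_i+W_j)(s+s')+1.8\,\kappa_{ij}.
\]
\end{lemma}

\begin{proof}
Suppose $\xi\ge1/4$. For fixed $\lambda$, the function $ws-\sigma_w$ is odd in
$\phi$. By Lemma~\ref{lem:K} its derivative is at least $0.131\xi-0.03>0$. The
claim follows from $\phi+\phi'\ge0$.

Now let $\xi<1/4$, so that $\phi>0$. We prove
$\sigma_w\le(w+W_i+W_j)s+0.9\kappa_{ij}$ for each dart. Put $D=\delta_i+\delta_j$,
$x=(1-9D)_+$, and $n=\phi/\bar u$. Concavity of $\epsilon$ gives
$W_i+W_j\ge0.445D+0.026(1-x^2)$. Also,
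\begin{equation}\label{eq:eta}
\eta_{ij}^2=\frac{4\bigl(h_ih_j+(h_i-h_j)^2/\lambda^2\bigr)}{3-\xi},\qquad
h_ih_j+(h_i-h_j)^2\le1+D+D^2 .
\end{equation}

\emph{Long darts.} Here (\ref{eq:eta}) gives $\kappa_{ij}\ge(x-3\xi)_+^2$. Let
$\gamma=90/(\pi\bar u\tan\bar u)$ if $\bar u\le45$, and $\gamma=0$ otherwise. From
$\xi\cos^2\bar u\le\sin(\bar u-\phi)\sin(\bar u+\phi)$ we get $n\le1-\gamma\xi$.
As $\gamma<3$,
\[
\kappa_{ij}\ge2nx(x-3\xi)-n^2x^2\ge n\bigl(x^2-\xi x(6-\gamma x)\bigr)
\ge n\bigl(x^2-(6-\gamma)\xi\bigr).
\]
Moreover $6-\gamma\le0.145\bar u$. For $\bar u\le45$ this follows from the tangent
to the convex function $\gamma$ at $30$, which has value $1.6539\ldots$ and slope
$-0.121\ldots$. Since $0.026s\ge0.052\phi/\sqrt3\ge0.9n$, we conclude that
\[
(W_i+W_j)s+0.9\kappa_{ij}\ge0.9n-0.1305\,\xi\phi .
\]
By Lemma~\ref{lem:K}, $w(s-K\phi-\chi\phi/16)\ge0.131\,\xi\phi$ covers the last
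term.

\emph{Short darts.} On $[30,60]$ the function $-\cos^2\phi/\cos^2\bar u$ has
derivative at least $0.02015$. So $\phi\le\bar u+49.7d$ and $n\le1+1.66D$. If
$x>0$, then $d<1/9$, and replacing $\lambda$ by $1$ increases the expression for
$\eta_{ij}^2$. Hence
\[
\kappa_{ij}\ge(1-8D-8D^2)^2\ge(1+0.83D)^2x^2\ge nx^2 .
\]
The resulting bound is trivial when $x=0$. Since $s\ge2\phi/\sqrt{3+d}$, we have
$(0.026+0.005d)s\ge0.03\phi\ge0.9n$. This proves the claim with $\beta=0.44$. If
$\bar u>45$, then $0.9n\le0.0184s$. The unused weight is then at least
$0.0076\,\epsilon(D)\ge0.0076\,d/d_{\max}\ge0.02d$, which allows $\beta=0.465$.
\end{proof}

\section{The Main Estimate}\label{sec:main}

Set $A=3\alpha+2.7$ and $\Phi(u)=180K(u)+81/u-A$. The function $\Phi$ is convex,
vanishes at $30$, and increases from there on. Number the darts of a triangle
$1,2,3$ in any order.

\begin{theorem}\label{thm:main}
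Every Delaunay triangle $T$ satisfies the following.
\begin{enumerate}
\item $\sigma_2(1)+\sigma_2(2)+\sigma_2(3)\ge A$.
\item $\sigma_2(1)+\sigma_{2.4}(2)+\sigma_{2.4}(3)+16.5\,d_1\ge A+0.4\alpha$.
\item The quantity $S(T)=\sum Z_2+81/\bar u-A$ is nonnegative. If $T$ is large,
then $S(T)\ge\Phi(u)+2.58(d_1+d_2+d_3)$.
\end{enumerate}
\end{theorem}

\subsection{Verifications in one variable}

For $30\le u\le50$ put
\[
z_1=\min(z,1),\qquad \xi_0=\min(4\sin^2u-1,\,1),\qquad
p=\theta\,\tfrac{\pi}{90}\tan u ,
\]
where $\theta=1,\ 0.97,\ 0.94$ on $[30,36]$, $(36,45]$, $(45,50]$ respectively.

\begin{lemma}\label{lem:table}
For $30\le u\le50$,
\begin{align}
(216-0.4u)K+81/u&\ge A+0.4\alpha-0.15(90-2u)\xi_0,\tag{a}\\
\beta s_0p&\ge2.4(K-m)+0.15z_1,\tag{b}\\
(\beta s_0+16.5)p&\ge2.4K-2m+0.015(u-30),\tag{c}\\
\Phi&\ge\max\bigl(30.6(g-1.226),\ \zeta(s_0)\bigr),\tag{d}
\end{align}
where $\zeta(s)=0.8(s-48.2)+(11.5\cot s-7)_+$.
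\end{lemma}

\begin{proof}
Inside each interval of Table~\ref{tab}, $\beta$ and $\theta$ are constant and
both sides of each inequality are convex. For the left side of (a), use
$K''\ge K'/u$. For its right side, $(90-2u)(4\sin^2u-1)$ is concave on $[30,45]$.
For (d), $\zeta$ is convex and increasing on $[35,90]$. The other cases are
immediate.

Replace the left side by its tangent at the point shown, using $s_0'=g$ and
$K'=(g-K)/u$. The difference of the two sides is then concave, and the table shows
that it is nonnegative at both endpoints.
\end{proof}

\begin{table}[ht]
\centering\small
\begin{tabular}{c|c|cc|cc|cc|cc}
interval&tangent at&\multicolumn{2}{c|}{(a)}&\multicolumn{2}{c|}{(b)}
&\multicolumn{2}{c|}{(c)}&\multicolumn{2}{c}{(d)}\\ \hline
$[30,32]$&30&0&.030&.054&.056&.001&.013&.038&.042\\
$[32,36]$&34&.026&.089&.056&.061&.013&.049&.037&.217\\
$[36,40]$&38&.079&.039&.046&.039&.021&.058&.207&.154\\
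$[40,43]$&42&.021&.068&.038&.026&.057&.093&.136&.048\\
$[43,45]$&44&.064&.107&.026&.008&.093&.114&.044&.066\\
$[45,48]$&46&.102&.452&.027&.016&.116&.142&.060&.159\\
$[48,50]$&50&.369&1.432&.014&.007&.139&.167&.081&.044
\end{tabular}
\caption{Tangent of the left side minus the right side, at the two endpoints,
rounded. The entry $0$ is exact.}
\label{tab}
\end{table}

\subsection{Large triangles}

Put $\tau=(\phi-u)_+$.

\begin{lemma}\label{lem:short}
A short dart of a large triangle has $d\ge p\tau$ and
\[
Z_w-wK\phi\ge\beta s_0d-w(K-m)\tau .
\]
\end{lemma}

\begin{proof}
Fix $u$. Then $d=1-\cos^2(u+\tau)/\cos^2u=\frac\pi{90}\tau M(u,\tau)\tan u$, where
$M$ is the mean of $\sin2\psi/\sin2u$ over $\psi\in[u,u+\tau]$. This mean
decreases in $u$, is concave in $\tau$, and is $1$ at $\tau=0$. By (\ref{eq:d}),
$\tau$ is at most $16.6$, $11.9$, $10.9$ when $u$ is at least $30$, $42$, $45$.
The first claim now follows from
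\[
M(36,16.6)>1,\quad M(42,16.6)>.97,\quad M(45,11.9)>.97,\quad M(50,10.9)>.94 .
\]
Since $30\le\psi\le60$, the derivative of $d$ varies by a factor of at most
$2/\sqrt3$ on $[u,\phi]$. So the mean of $d$ there is at most
$d/(1+\sqrt3/2)<0.54d$. By (\ref{eq:ds}) and Jensen's inequality,
$s-s_0\ge m\tau/(1+0.18d)$. As $\beta/w>0.18$, it follows that
$(w+\beta d)(s-s_0)\ge wm\tau$. This is the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for large triangles]
Lemma~\ref{lem:short}, (b), and (c) give, for every dart,
\begin{equation}\label{eq:surplus}
\begin{gathered}
Z_w-wK\phi\ge0.15z_1\tau,\qquad Z_2-2K\phi\ge\beta s_0d/6\ge2.58d,\\
Z_2-2K\phi+16.5d\ge\bigl(0.4K+0.015(u-30)\bigr)\tau .
\end{gathered}
\end{equation}
Since $\sum\phi=90$, part (3) follows.

Put $\phi_*=90-2u-\sum\tau$. The numbers $u-\phi$ of the long darts sum to
$u-\phi_*$, so every $\phi\ge\phi_*$. We claim that
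\begin{equation}\label{eq:chi}
\sum\chi\phi\ge\xi_0\phi_*\ \text{ if }\phi_*\ge0,\qquad
\sum\chi\phi\ge z_1\phi_*\ \text{ if }\phi_*<0 .
\end{equation}
The second bound holds because $\chi\le z_1$ and at most one $\phi$ is negative.
In the first case $u\le45$, so $\xi$ is a concave, hence subadditive, function of
$u-\phi\in[0,u]$. Thus $\sum\chi$ is at least the value of $\xi$ at $\phi_*$. That
is at least its value $\xi_0$ at $90-2u$, and the claim follows.

In particular $\sum\chi\phi\ge-z_1\sum\tau-(2u-90)_+$. With (\ref{eq:surplus}) and
$\Phi(45)>6$, this gives (1).

For (2), we deduce from (\ref{eq:chi}) that
\begin{equation}\label{eq:chi2}
\sum\chi\phi\ge(90-2u)\xi_0-0.1(u-30)\tau_1-z_1(\tau_2+\tau_3).
\end{equation}
Indeed, $\xi_0\le z_1$ and $\xi_0\le0.1(u-30)$ always. If $u\ge35$, then also
$z_1\le0.1(u-30)$, while if $u\le35$, then $\tau_1<90-2u$.

The left side of (2) equals
\begin{multline*}
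(216-0.4u)K+81/u+0.15\sum\chi\phi
+\Bigl[\sum(Z_w-wK\phi)+16.5d_1-0.4K\tau_1\Bigr]\\
+\bigl[0.4K(u-\phi_1)_+-0.025\chi_1\phi_1\bigr].
\end{multline*}
The last bracket is nonnegative, because $\chi_1\le0.043(u-\phi_1)_+$. By
(\ref{eq:surplus}), the first bracket pays for the $\tau$ terms of
(\ref{eq:chi2}). What remains is (a).
\end{proof}

\subsection{Deformation of small triangles}

Enlarge a small triangle, keeping its three values of $\phi$ fixed, until
$R^2=4/3$. Each $Z_w$ varies continuously. Throughout, (\ref{eq:d}) gives
$\phi\le46.52$, and positive values of $s$ are at most $\min(52.25,\,1.225\phi)$.

While a dart is long, $dZ_w/d(R^2)\le w\phi_+/15$ by Lemma~\ref{lem:K}. While it
is short, (\ref{eq:ds}) gives
\[
\frac{dZ_w}{d(\lambda^2)}\le s\Bigl(\frac w6\cdot\frac{180\tan s}{\pi s}-0.44\Bigr).
\]
The quotient $180\tan s/(\pi s)$ is less than $1.417$, and less than $1.32$ if
$\phi\le40$. So for short darts,
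\begin{equation}\label{eq:rates}
\frac{dZ_{2.4}}{d(\lambda^2)}\le0.16\phi,\qquad
\frac{dZ_2}{d(\lambda^2)}\le1.7,\qquad
\frac{dZ_2}{d(\lambda^2)}\le0\ \text{ if }\phi\le40 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main} for small triangles]
Let $\ell(\phi)=\alpha+\sqrt6(\phi-30)$ be the tangent to $2s_0$ at $30$. Parts
(1) and (3) follow once $Z_2+\min(0,\chi\phi/8)\ge\ell(\phi)$ is shown for each
dart.
\begin{itemize}
\item If $\phi<0$, the left side is at least
$(2K(30)+1/24)\phi\ge\sqrt6\,\phi>\ell(\phi)$.
\item If $0\le\phi\le30$, then $Z_2$ is least when $\lambda=1$. There it equals
$2s_0(\phi)\ge\ell(\phi)$.
\item If $\phi>30$, Lemma~\ref{lem:short} gives $Z_2\ge\ell(\phi)+0.04(\phi-30)$
at $R^2=4/3$. Shrinking can lower $Z_2$ only if $\phi>40$. In that case $d>0.217$
from the start, so the loss is at most $1.7(d_{\max}-0.217)<0.4$.
\end{itemize}

For (2), put $H=Z_2(1)+Z_{2.4}(2)+Z_{2.4}(3)+16.5d_1$. At $R^2=4/3$,
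(\ref{eq:surplus}) gives
\begin{equation}\label{eq:H}
H\ge3.4\alpha+0.47(30-\phi_1)_++0.05(\tau_2+\tau_3),\qquad \tau=(\phi-30)_+ .
\end{equation}
If some $\phi$ is negative, the other two exceed $43$, and
$|\phi|=\sum\tau-30\le\tau_2+\tau_3$. As $\chi\le1/3$, the last term of
(\ref{eq:H}) therefore pays for any negative term $w\chi\phi/16$.

Now shrink the triangle, and measure rates per unit of $R^2$. Each of the darts
$2,3$ lowers $H$ at a rate of at most $0.16\min(\phi_+,30)$, since
$\phi\cos^2\phi<30$. Their joint rate is at most $0.16\min(60,\,90-\phi_1)$.

While dart $1$ is short, it raises $H$ at a rate of at least $14.8\cos^2\phi_1$.
This exceeds the joint rate. For $\phi_1\le30$ that is clear. On $[30,46.52]$ the
ratio $\cos^2\phi/(90-\phi)$ decreases, and at the right endpoint the comparison
reads $7.00>6.96$.

While dart $1$ is long, $H$ falls at a rate of at most $9.6+4=13.6$. This lasts
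for a range of $R^2$ of length at most $4/3-\sec^2\phi_1\le0.027(30-\phi_1)$. The
loss is thus at most $0.37(30-\phi_1)$, which (\ref{eq:H}) covers. Adding
$81/\bar u=2.7$ gives (2).
\end{proof}

\section{Classification of Triangulations}\label{sec:class}

\subsection{Degrees}

Triangulations here have no loops or multiple edges.

\begin{lemma}\label{lem:graph}
A triangulation of the sphere with $N\ge13$ vertices, all of degree $4$, $5$, or
$6$, has two nonadjacent vertices of degree $6$.
\end{lemma}

\begin{proof}
Let $n_k$ count the vertices of degree $k$. Euler's formula gives
$n_6=n_4+N-12$. Suppose that the vertices of degree $6$ are pairwise adjacent.
Then $n_6\le4$ and $n_4\le3$.

\emph{There is no separating triangle.} For a side $U$ of a separating triangle,
let $e(U)$ count the edges from its corners into $U$. Each corner has at least one
such edge. If some corner has just one, its other end $v$ is adjacent to all three
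corners. Then $v$ and the other two corners bound a smaller side $U'$, which
contains vertices because $\deg v\ge4$, and $e(U)=e(U')+6-\deg v\ge e(U')$. By
induction, $e(U)\ge6$ always. The two sides together have at most $12$ such edges,
so $e(U)=6$ always.

In a minimal side, every corner therefore has two inward edges. Their ends form a
triangle, which is a face by minimality. This gives three vertices of degree $4$.
Both sides of a separating triangle contain a minimal side, so $n_4\ge6$, which is
false.

\emph{The count.} There is now no complete graph on four vertices, so some face
$F$ contains all vertices of degree $6$. The other neighbors of its vertices form
a simple cycle $C$, whose length $l\le9$ is the degree sum of $F$ minus $9$. Let
$I$ be the set of vertices in the disk beyond $C$, and let $\Delta$ count the
vertices of degree $4$ in $C\cup I$. Euler's formula gives
\[
N=l+6-\Delta,\qquad |I|=3-\Delta .
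\]
Hence $l\ge7+\Delta$, and $I$ is not empty.

Each vertex of $C$ sends at most two edges into the disk. If a chord of $C$
borders a face with a vertex in $I$, both its ends have used their two edges. The
face on its other side then has two sides on $C$, and their common vertex has
degree $4$. Every chord is of this kind, as one sees by walking from it through
adjacent faces toward $I$. Removing the cut-off faces leaves a disk without
chords, so $I$ is connected.

Let $e_I\ge|I|-1$ be the number of edges within $I$. The disk has $3|I|+l-3$
interior edges. Counting them as chords and as edges that meet $I$ gives
\[
3|I|+l-3\le\Delta+5|I|-e_I,\qquad\text{so}\qquad l\le4+\Delta+|I|=7 .
\]
Thus $\Delta=0$, $e_I=2$, and $I$ is a path on three vertices. Its middle vertex
has degree $5$, so some vertex of $C$ is adjacent to all three. That vertex sends
three edges into the disk, a contradiction.
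\end{proof}

\subsection{The surplus}

\begin{theorem}\label{thm:sum}
If $N\ge13$, then
\[
1.8\sum_{i<j}\kappa_{ij}\ge(2N-4)A-360\sum_i(1+W_i)+\Gamma-\sum_i\Pi(\delta_i)
\]
holds with at least one of the choices
\begin{align*}
\Gamma&=50.53,&\Pi(\delta)&=66\delta;\\
\Gamma&=45,&\Pi(\delta)&=33\delta+66(\delta-0.175)_+ .
\end{align*}
\end{theorem}

\begin{proof}
\emph{Suppose that no vertex has degree $3$.} By Lemma~\ref{lem:graph} we can
mark either one vertex of degree at least $7$ or two nonadjacent vertices of
degree $6$. Take $w=2.4$ on the edges at marked vertices and $w=2$ elsewhere. By
Lemma~\ref{lem:edge}, the total score is at most
\[
360\sum(1+W_i)+1.8\sum\kappa_{ij}+0.4\cdot360\cdot(\text{number of marks}).
\]
No triangle has two marks. Apply Theorem~\ref{thm:main}(2) to each marked
triangle, with dart $1$ opposite the mark, and apply (1) to the other triangles.
By (\ref{eq:d}), a mark of degree $k$ makes a net contribution of at least
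$0.4(k\alpha-360)-33\sum\delta_i$. Both $0.8(6\alpha-360)$ and $0.4(7\alpha-360)$
exceed $50.53$. This gives the first choice.

\emph{Suppose that $x_k$ has degree $3$.} Take $w=2$ everywhere. The terms
$\chi\phi$ have nonnegative sum on each edge and can be dropped. It is therefore
enough to show $\sum_TS(T)\ge\Gamma-\sum\Pi(\delta_i)$ for the second choice. Let
$T$ be a triangle at $x_k$, with darts $1,2$ at that vertex and angle
$\Theta=s_1+s_2$.

If $\phi_3\ge0$, then $\Theta\le2\arctan g$. This follows from the concavity of
$s$ in $\phi\ge0$ at fixed $R$, and is clear if $s_1$ or $s_2$ is negative. In
particular $\Theta<116$, and $\Theta<102$ if $T$ is small. For large $T$ we have
$2\arctan g\le109.472+38.2(g-\sqrt2)$. By (d), in either case,
\begin{equation}\label{eq:acute}
S(T)\ge0.8(\Theta-102.3).
\end{equation}

If $\phi_3<0$, the triangle $T'$ across side $3$ has $\phi'\ge|\phi_3|$, and so
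$R'\ge R$. We claim that
\begin{equation}\label{eq:obtuse}
S(T)+S(T')\ge0.8(\Theta-96.4)-16.5(d_1+d_2).
\end{equation}
For large $T$, (\ref{eq:trig}) gives
\[
\cos s\ge\sqrt{3(1-d)/(3+d)}\,\cos s_0\ge(1-0.679d)\cos s_0,
\]
and hence $s\le s_0+39d\cot s_0$. Then (d) and $d\le d_{\max}$ yield
\[
\Phi(u)+2.58d\ge0.8(s-48.2)-16.5d .
\]
Add this for the darts $1,2$, and use Theorem~\ref{thm:main}(3) with
$S(T')\ge\Phi(u)$. For small $T$, the value of $s$ is at most its value at $u=30$
with the same $\lambda$. So $s\le35.27+55.2d$, and the right side of
(\ref{eq:obtuse}) is negative. This proves the claim.

The three angles $\Theta$ sum to $360$. So the number $j$ of triangles at $x_k$
with $\phi_3<0$ is $1$, $2$, or $3$. The triangles $T,T'$ involved are distinct,
since $N>4$. Summing (\ref{eq:acute}) and (\ref{eq:obtuse}) gives
\[
\sum_TS(T)\ge47.2-33\sum_i\delta_i-(j-1)(33\delta_k-4.72)
\ge45-33\sum_i\delta_i-66(\delta_k-0.175)_+ .\qedhere
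\]
\end{proof}

\section{Completion of the Proof}\label{sec:end}

By Theorem~\ref{thm:ft}, we may assume that $\sum L(\delta_i)>12$, and it remains
to show $V>\dod$. Let $n$ count the indices with $\delta_i<0.175$. Then
$N\ge n\ge13$, and the sum of these $\delta_i$ is less than $0.175(n-12)$.

Combine Lemma~\ref{lem:caps} with Theorem~\ref{thm:sum}. The constants that arise
are
\[
\nu=2A-360-196c(1)=20.372\ldots,\quad
196(\vol B-\dod)-4A+13\nu=-44.060\ldots .
\]
The result is
\begin{equation}\label{eq:final}
196(V-\dod)\ge\Gamma-44.07+\nu(N-13)+\sum_i\bigl(G(\delta_i)-\Pi(\delta_i)\bigr),
\end{equation}
where
\[
G(\delta)=196\pi\bigl((t^2-1)\delta-\delta^2-\delta^3/3\bigr)
-160.2\,\delta-9.36\,\epsilon(\delta).
\]
On $[0,1/9]$ we have $G\ge30.66\delta+142\delta^2-206\delta^3$. On $[1/9,t-1]$ the
function $G$ is concave, with $G(0.175)>5.53$ and $G(t-1)>-2.56$. Consequently
\begin{align*}
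G(\delta)&\ge30.6\,\delta&&\text{for }\delta\le0.175,\\
G(\delta)-\Pi(\delta)\ge G(\delta)-66\delta&>-19.7>-\nu
&&\text{for }\delta\ge0.175 .
\end{align*}
For the two choices of $\Gamma$ and $\Pi$, the right side of (\ref{eq:final}) is
therefore at least
\[
6.46+\nu(n-13)-6.195(n-12)\qquad\text{or}\qquad 0.93+\nu(n-13)-0.42(n-12).
\]
Both are positive for $n\ge13$. Hence $V>\dod$, and Theorem~\ref{thm:dodec} is
proved.\qed

\begin{thebibliography}{99}\small
\bibitem{An04} K. M. Anstreicher, The thirteen spheres: a new proof,
\emph{Discrete Comput. Geom.} 31 (2004), 613--625.
\bibitem{An13} K. M. Anstreicher, An approach to the dodecahedral conjecture based
on bounds for spherical codes, in \emph{Discrete Geometry and Optimization},
Springer, 2013, 33--44.
\bibitem{BS} K. B\"or\"oczky and L. Szab\'o, Arrangements of 13 points on a
sphere, in \emph{Discrete Geometry}, Dekker, 2003, 111--184.
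\bibitem{FT43} L. Fejes T\'oth, \"Uber die dichteste Kugellagerung,
\emph{Math. Z.} 48 (1943), 676--684.
\bibitem{FT64} L. Fejes T\'oth, \emph{Regular Figures}, Pergamon, 1964.
\bibitem{DSP} T. C. Hales, \emph{Dense Sphere Packings: A Blueprint for Formal
Proofs}, Cambridge University Press, 2012.
\bibitem{Ha} T. C. Hales, The strong dodecahedral conjecture and Fejes T\'oth's
conjecture on sphere packings with kissing number twelve, arXiv:1110.0402.
\bibitem{HM} T. C. Hales and S. McLaughlin, The dodecahedral conjecture,
\emph{J. Amer. Math. Soc.} 23 (2010), 299--344.
\bibitem{Hs} W.-Y. Hsiang, \emph{Least Action Principle of Crystal Formation of
Dense Packing Type and Kepler's Conjecture}, World Scientific, 2001.
\bibitem{Le} J. Leech, The problem of the thirteen spheres, \emph{Math. Gazette}
40 (1956), 22--23.
\bibitem{Ma} H. Maehara, The problem of thirteen spheres---a proof for
undergraduates, \emph{European J. Combin.} 28 (2007), 1770--1778.
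\bibitem{Mo} J. Moln\'ar, On the $\rho$-system of unit circles, \emph{Ann. Univ.
Sci. Budapest. Sect. Math.} 20 (1977), 195--203.
\bibitem{Mu} D. J. Muder, Putting the best face on a Voronoi polyhedron,
\emph{Proc. London Math. Soc.} 56 (1988), 329--348.
\bibitem{MT} O. R. Musin and A. S. Tarasov, The strong thirteen spheres problem,
\emph{Discrete Comput. Geom.} 48 (2012), 128--141.
\bibitem{Ri} I. Rivin, Euclidean structures on simplicial surfaces and hyperbolic
volume, \emph{Ann. of Math.} 139 (1994), 553--580.
\bibitem{Ro} C. A. Rogers, The packing of equal spheres, \emph{Proc. London Math.
Soc.} 8 (1958), 609--620.
\bibitem{SW} K. Sch\"utte and B. L. van der Waerden, Das Problem der dreizehn
Kugeln, \emph{Math. Ann.} 125 (1953), 325--334.
\end{thebibliography}

\end{document}
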